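\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title[Separatrices for foliations with small dicritical locus]
{Separatrices for foliations with dicritical locus of codimension at least four}
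\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A germ of codimension one foliation which is non-dicritical outside an analytic
set of codimension four has an invariant hypersurface. The number four is
optimal. The homogeneous case contains Pereira's theorem on algebraic
separatrices in $\mathbb P^n$, $n\ge 4$, as well as the case $n=3$. The proof
combines a local version of Rossi's continuation theorem with an inequality of
Hartogs type for the residues of Bott's connection.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The following problem goes back to Thom.

\begin{problem}\label{Pb:Thom}
Which germs of codimension one holomorphic foliations on $(\C^n,0)$ leave
invariant a hypersurface through the origin?
\end{problem}

For $n=2$ all of them do, by Camacho and Sad \cite{CS}. In higher dimension the
non-dicritical ones do, by Cano and Cerveau \cite{CC} and Cano and Mattei
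\cite{CM}, while Jouanolou \cite{J} found dicritical germs on $(\C^3,0)$ which
do not. Positive results for dicritical germs are known in the presence of extra
structure, such as commuting vector fields \cite{RR} or a toric reduction of
singularities \cite{CMS}.

The cone over a foliation of $\mathbb P^n$ is always dicritical at its vertex,
and for cones Problem \ref{Pb:Thom} asks for an invariant algebraic
hypersurface. A conjecture of Brunella predicts one when $n\ge3$, unless the
leaves are covered by algebraic subvarieties of codimension two. Pereira
\cite{P} proved that non-dicritical foliations of $\mathbb P^n$ have such a
hypersurface when $n\ge 4$. In local terms: a cone of dimension at least five
which is dicritical only at its vertex has a separatrix. In $\mathbb P^3$ he
obtained algebraic separatrices when a singular curve lies on two semi-local
separatrices \cite[\S4.3]{P}, and later under an irrationality condition on the
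residues of Bott's connection \cite{P2}.

\subsection{Existence of separatrices}
We show that homogeneity can be dropped from Pereira's theorem, and we reach the
optimal dimension.

\begin{THM}\label{THM:A}
Let $\F$ be a germ of codimension one foliation on $(\C^n,0)$, $n\ge4$, which is
non-dicritical outside an analytic set of codimension at least four. Then $\F$
leaves invariant a germ of hypersurface through the origin. This hypersurface
can be chosen to contain all the separatrices through all nearby points of the
codimension two components of $\sing(\F)$.
\end{THM}

Nothing is assumed at the dicritical points, and saddle-nodes are allowed.
Four cannot be replaced by three: the product of Jouanolou's example by
$\C^{n-3}$ is dicritical only along $\{0\}\times\C^{n-3}$ and has no separatrix
at the origin.

\subsection{Algebraic separatrices}
For cones, Theorem \ref{THM:A} reads as follows.

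\begin{COR}\label{COR:B}
Let $\F$ be a codimension one foliation on $\mathbb P^n$, $n\ge3$, which is
non-dicritical outside an algebraic set of codimension at least four. Then $\F$
has an invariant algebraic hypersurface. Moreover, every separatrix through a
point of a codimension two component of $\sing(\F)$ is algebraic.
\end{COR}

\subsection{Continuation across a dicritical point}
The essential case is that of a germ on $(\C^4,0)$ which is dicritical only at
the origin. Its separatrices form a hypersurface $V$ in a neighborhood of a
punctured surface, and we have to continue $V$ to the origin. Bott's connection
gives a closed meromorphic $1$-form $\eta$ on $V$. Assuming that there is no
separatrix at the origin, we argue in three steps.

First, sheets of $V$ which can be told apart along their intersection can be
continued. As in \cite{R} and \cite[\S3.3]{P}, we prove this by moving one sheet
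against the other. We deduce that the residues of $\eta$ are non-negative
rational numbers. The weights used for this purpose are a variant of the
logarithmic models of Cano and Corral \cite{CCo}, and saddle-nodes are oriented
as in Toma's proof \cite{T} of the Camacho--Sad theorem.

Second, the residue divisor of $\eta$ being effective, an inequality of Hartogs
type bounds from below the order at the origin of functions vanishing on it.

Third, on a three-dimensional section, we construct a function which violates
this bound. The construction takes place on the partial separatrices of
\cite{CRV,CMS}.

The idea of extracting positivity from the residues of Bott's connection appears
in \cite{P2}. The use of jet determinants and auxiliary functions is modeled on
classical algebraization arguments, see for instance \cite{BCL}.

\subsection{Structure of the paper}
Section \ref{S:review} collects the facts we need about non-dicritical
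foliations. The three steps occupy Sections \ref{S:Rossi}, \ref{S:Hartogs} and
\ref{S:functions}. They are put together in Section \ref{S:proofs}.

\section{Separatrices of non-dicritical foliations}\label{S:review}

Foliations are holomorphic and of codimension one. They are locally defined by
an integrable $1$-form $\omega$ whose zero set $\sing(\F)$ has codimension at
least two. We write $S$ for the union of the codimension two components of
$\sing(\F)$. A \emph{separatrix} at $p$ is an irreducible, convergent, germ of
invariant hypersurface at $p$. Two distinct separatrices at $p$ intersect along
branches of $S$. Representatives of germs are shrunk whenever needed.

\subsection{Dicritical points}
A germ of foliation is \emph{dicritical} if some sequence of blow-ups, with
smooth centers tangent to the foliation, creates a non-invariant exceptional
divisor. See \cite[\S2.1]{CM} for equivalent formulations. A non-dicritical germ
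remains so after taking its product with a disc, or its restriction to a
submanifold on which $\omega$ still vanishes in codimension at least two.

\subsection{Reduction of singularities}
We use reduction of singularities only in dimensions two \cite{Se} and three
\cite{CC,Ca}. Item (3) below is the prolongation argument of
\cite[Part IV]{CC}.

\begin{thm}\label{T:reduction}
Let $\G$ be a germ of foliation on $(\C^m,0)$, $m\in\{2,3\}$. There is a
composition $\pi\colon Y\to(\C^m,0)$ of blow-ups with smooth centers tangent to
the foliation, the first center being the origin, whose exceptional divisor $\E$
has simple normal crossings and which has the following properties.
\begin{enumerate}
\item At each point of $Y$ there are an integer $\tau\le m$ and formal
coordinates in which $\pi^*\G$ is defined by
\begin{equation}\label{E:simple}
\sum_{i=1}^{\tau}\lambda_i\frac{dx_i}{x_i}
\qquad\text{or}\qquad
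\sum_{i=1}^{s}q_i\frac{dx_i}{x_i}
+\psi(x_1^{q_1}\cdots x_s^{q_s})\sum_{i=2}^{\tau}\lambda_i\frac{dx_i}{x_i}.
\end{equation}
In the first form no $\lambda_i$ vanishes. In the second, $1\le s\le\tau$, the
$q_i$ are positive integers, $\psi(0)=0$, and $\lambda_i\psi\neq0$ for $i>s$.
The hyperplanes $\{x_i=0\}$, $i\le\tau$, are the only formal invariant
hypersurfaces. Those with $i>s$ in the second form are called \emph{weak}; the
others always converge.
\item The components of $\E$ at the point are coordinate hyperplanes, and they
include at least $\tau-1$ of the invariant ones. If $\tau<m$, the foliation is
analytically the product of a foliation in dimension $\tau$ by a polydisc.
\item If an irreducible curve of $\sing(\pi^*\G)$ lies, near one of its points,
in a convergent invariant surface not contained in $\E$, then it does so near
each of its points.
\end{enumerate}
\end{thm}

When $\G$ is non-dicritical, the surfaces in (3) glue to finitely many closed
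surfaces of $Y$. Their images are the separatrices at the origin, and they
contain the separatrices through the nearby singular points.

\subsection{General sections}\label{S:sections}
Let $\F$ be a germ on $(\C^n,0)$ which is non-dicritical outside a set of
codimension three. Generic equireduction \cite{CM} provides a germ of analytic
set $S'$ of codimension at least three, containing $\sing(\F)\setminus S$, with
the following property. Near a point of $S\setminus S'$ the set $S$ is smooth,
and a sequence of blow-ups with centers \'etale over $S$ reduces the
singularities of all the plane sections transverse to $S$. Its exceptional
divisor is invariant, and near each of its singular points the resulting
foliation is the product of a reduced plane singularity by a polydisc.

Hence, at a point of $S\setminus S'$, the separatrices of $\F$ correspond
bijectively to those of any section transverse to $S$. Their normalizations are
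smooth, and the preimage of $S$ in each of them is a smooth hypersurface \'etale
over $S$.

A \emph{general section} is a germ of submanifold cut out by general polynomials
of degree at most two vanishing at the origin. These polynomials have arbitrary
$1$-jets at any other point. By Sard's theorem, a general section is transverse
to the strata of $\sing(\F)$ away from the origin, and its tangencies with the
leaves are isolated. The tangencies are then isolated points of an analytic set,
so there are none in a punctured neighborhood of the origin.

The next lemma is the lifting argument of Cano and Mattei.

\begin{lemma}\label{L:lift}
Let $H$ be a general section of dimension three and let $W\subset H$ be a germ
of invariant surface at the origin. There is a germ of invariant hypersurface
$V'$ with $V'\cap H=W$. If $W$ contains the separatrices of $\F|_H$ at all the
points of $(S\cap H)\setminus\{0\}$, then $V'$ contains the separatrices of $\F$
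at all the points of $S$ near the origin.
\end{lemma}

\begin{proof}
A point $p\in W\setminus\{0\}$ is either regular, with $H$ transverse to the
leaf, or in $S\setminus S'$, with $H$ transverse to $S$. In both cases exactly
one germ of invariant hypersurface at $p$ cuts $H$ along $W$. These germs glue
along $W\setminus\{0\}$. Take coordinates $(z_1,z_2,z_3,w)$ such that
$H=\{w=0\}$ and $W$ is finite over the $(z_1,z_2)$-plane. For $(z_1,z_2)$ in a
spherical shell and $w$ small, the glued hypersurface is defined by a monic
polynomial in $z_3$. The coefficients extend to the inside of the shell by
Hartogs' theorem, and the extended polynomial defines $V'$.

The separatrices at the points of $S\setminus S'$ form a finite covering of
$S\setminus S'$, on which being contained in $V'$ is an open and closed
condition. Every component of $S$ meets $H\setminus\{0\}$. Under the last
hypothesis $V'$ therefore contains all these separatrices, and so $S\subset V'$
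by \cite{CS}. A separatrix at a point of $S$, if not contained in $V'$, would
meet $V'$ along a branch of $S$. It would then pass through points of
$S\setminus S'$, which is a contradiction.
\end{proof}

\subsection{Semi-local separatrices}
At a non-dicritical point, the remark after Theorem \ref{T:reduction} gives a
surface $W$ satisfying the last hypothesis of Lemma \ref{L:lift}. We obtain the
following form of the results of \cite{CC,CM}; compare \cite[\S2.4]{P}.

\begin{prop}\label{P:semilocal}
If $\F$ is a non-dicritical foliation on a manifold of dimension at least three,
there is an invariant hypersurface $V\supset S$, closed in a neighborhood of
$S$, whose germ at each $p\in S$ is the union of all the separatrices at $p$.
\end{prop}

\subsection{Bott's form}
Fix $\omega$. Near a regular point write $\omega=u\,df$. The restriction $\eta$
of $du/u$ to the leaves does not depend on this choice. It is closed, and it
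agrees with the restriction of $-i_vd\omega/\omega(v)$ for any vector field $v$
transverse to the leaf. Thus $\eta$ induces a closed meromorphic $1$-form on any
manifold which is mapped into an invariant hypersurface, but not into
$\sing(\F)$. Its poles lie over $\sing(\F)$.

Let $\theta$ be a closed meromorphic $1$-form on a smooth surface, with residue
divisor $\Res\theta$. We will use two standard facts, see \cite[\S3]{P2}. If $T$
is a compact curve, then $\Res\theta\cdot T=0$. If $C$ is a germ of irreducible
curve which is not a pole of $\theta$, then the residue of $\theta|_C$ is
$\Res\theta\cdot C$.

\section{Continuation of separatrices}\label{S:Rossi}

In this section and the next, $\F$ is a germ on $(\C^4,0)$ which is
non-dicritical outside the origin, and $S\ne\emptyset$. Let $V$ be the
hypersurface along $S\setminus\{0\}$ given by Proposition \ref{P:semilocal}, let
$\nu\colon\tilde V\to V$ be its normalization, and put
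\[
\tilde S=\nu^{-1}(S\setminus\{0\}),\qquad Q=\tilde S\times_S\tilde S .
\]
We identify the points of $\tilde S$ over $p$ with the separatrices at $p$. Each
of them contains a branch of $S$, and any two share one. Hence $\tilde S$ and
$Q$ have pure dimension two.

Choose coordinates $(x,y,t_1,t_2)$ such that $t=(t_1,t_2)$ is a finite map from
$S$ onto a ball $B\subset\C^2$, with $S\cap t^{-1}(0)=\{0\}$. The spaces
$\tilde S$ and $Q$ are finite over $B\setminus\{0\}$, so the number of their
irreducible components is bounded independently of the radius of $B$. We may
thus assume that these components remain irreducible over all smaller punctured
balls.

\subsection{A local version of Rossi's Theorem}

\begin{prop}\label{P:Rossi}
Let $Q'\subset Q$ be a non-empty open and closed subset, disjoint from the
diagonal. There is a germ of invariant hypersurface at the origin which contains
the separatrix $a$ for every $(a,b)\in Q'$ close enough to the origin.
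\end{prop}

\begin{proof}
Consider the map between spaces of dimension six
\[
\Phi\colon\tilde V\times\tilde V\to\C^2\times\C^4,\qquad
\Phi(a,b)=\bigl(t(\nu(a)),\,\nu(a)-\nu(b)\bigr).
\]
Distinct branches of $V$ meet only along $S$, so $Q'$ is open and closed in
$\Phi^{-1}(B\times\{0\})$. Let $\Omega=\{r_1<|t|<r_2\}$ be relatively compact in
$B\setminus\{0\}$. The part of $Q'$ over $\overline\Omega$ is compact. It has a
relatively compact neighborhood whose boundary misses
$\Phi^{-1}(\overline\Omega\times\{0\})$. If $B_\eps\subset\C^4$ is a ball of
small radius $\eps<r_2$, the part of this neighborhood over
$\Omega\times B_\eps$ is a finite branched covering of $\Omega\times B_\eps$.

On this covering $x(\nu(a))$ and $y(\nu(a))$ satisfy monic equations with
coefficients holomorphic on $\Omega\times B_\eps$. By Hartogs' theorem the
coefficients extend to $\{|t|<r_2\}\times B_\eps$. The two equations then define
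an analytic subset $X$, of pure dimension six, of
\[
\{(z,z')\in\C^4\times\C^4 : |t(z)|<r_2,\ |z-z'|<\eps\}.
\]

Let $Q''$ be one of the finitely many irreducible components of $Q'$ over
$\{0<|t|<r_2\}$. By the identity principle on the normal space
$\tilde V\times\tilde V$, the map $\nu\times\nu$ sends a whole neighborhood of
$Q''$ into an irreducible component $X_1$ of $X$. An open subset of $X_1$ lies
in $V\times V$, so the first projection has generic rank three on $X_1$ and its
image has measure zero.

Take $(a_0,b_0)\in Q''$ very close to the origin. The slice
$\{z:(z,\nu(b_0))\in X_1\}$ is a proper analytic subset of the ball
$B_{\eps/2}$, and it contains $a_0$. Its irreducible component containing $a_0$
is an invariant hypersurface. Since $Q''$ is connected over small punctured
balls, this hypersurface contains $a$ for all $(a,b)\in Q''$ near the origin.
Being closed, it contains the origin.
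\end{proof}

\subsection{Levels and weights}
To apply Proposition \ref{P:Rossi} we need locally constant functions on $Q$.
Let $\G$ be a singular non-dicritical germ on $(\C^m,0)$, $m\in\{2,3\}$, and let
$\pi$ be as in Theorem \ref{T:reduction}. Let $\D$ be the union of $\E$ and of
the strict transforms of the separatrices. Where two components $D=\{x=0\}$ and
$D'=\{x'=0\}$ of $\D$ meet, the transverse singularity is either a saddle-node,
or non-degenerate with linear part $\lambda x'dx+\lambda'x\,dx'$.

A \emph{level function} assigns an integer $h(D)$ to each component of $\D$, in
such a way that $\min h=0$, that $h(D)=h(D')$ at non-degenerate intersections,
and that $h(D')=h(D)+1$ at saddle-nodes where $D'$ is weak. Given $h$, a
\emph{weight function} assigns numbers $w(D)\in\C^*$ such that, at every
intersection,
\[
\frac{w(D)}{w(D')}=
\begin{cases}
\lambda/\lambda' & \text{if } h(D)=h(D')=0,\\
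k & \text{if } h(D)=0,\ h(D')=1, \text{ and the Milnor number is } k+1,\\
1 & \text{if } h(D)>0 \text{ and } h(D')>0.
\end{cases}
\]

\begin{lemma}\label{L:weights}
There is a unique level function, and a weight function which is unique up to a
constant factor. The divisor $M=\sum_{h(D)=0}w(D)D$ has degree zero on every
compact curve in its support. At least one separatrix has level zero.
\end{lemma}

\begin{proof}
At a point of $\pi^{-1}(0)$, the conditions on the differences of levels have a
solution which is unique up to an additive constant: give level $c+1$ to the
weak hyperplanes in \eqref{E:simple} and level $c$ to the others. The local
solutions form a locally constant sheaf on $\pi^{-1}(0)$. This fiber is simply
connected, since $\pi$ is a composition of blow-ups with smooth centers. Hence
$h$ exists and is unique.

The same argument applies to $w$, once we exhibit local solutions. The
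hyperplanes which are not weak belong to $\D$, so $c\ge0$. If $c>0$, take $w=1$.
If $c=0$, take the weights $\lambda_i$ in the first form, and the weights $q_i$
in the second form with $s=\tau$. In the remaining case take $q_i\ord\psi$ for
$i\le s$ and $1$ for $i>s$.

A component $D$ of level zero is nowhere weak. Its Camacho--Sad index is
therefore zero along saddle-nodes, and it is $-w(D')/w(D)$ along a
non-degenerate intersection $D\cap D'$. The index formula (\cite{CS},
\cite[\S3.4]{P2}) says that $M|_D$ has zero Chern class.

If no separatrix had level zero, $M$ would be a non-zero exceptional divisor.
For $m=2$ this contradicts the negative definiteness of contracted curves. For
$m=3$ we get the same contradiction on a surface of $Y$. We take a general
relatively very ample surface if the support of $M$ is compact, and otherwise
the preimage of a general plane through a general point of a curve onto which a
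component of $M$ is mapped.
\end{proof}

For $m=2$, the levels of the separatrices and the ratios of their weights do not
depend on $\pi$. Indeed, $h$ and $w$ extend when a point of $\E$ is blown up.
The new curve receives the smallest level of the components of $\D$ through the
point. Its weight is the sum of the weights of those of level zero if there are
any, and their common weight otherwise.

\begin{lemma}\label{L:plane}
Suppose that $m=2$ and that all the separatrices have the same level and the
same weight. Then, on the normalization of each separatrix, $\eta$ has at worst
a simple pole, with a non-negative rational residue.
\end{lemma}

\begin{proof}
The separatrices have level zero, and we give them weight one. Write
$M=\sum m_DD$. The equations $M\cdot D=0$ for the exceptional curves of level
zero, together with negative definiteness, show that the $m_D$ are non-negative
rational numbers. Thus $M\cdot D\ge0$ for every exceptional curve $D$.

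Let $\ell_D$ be the order of $\pi^*\omega$ along $D$, and put
$\Lambda=\sum_{D\subset\D}(\ell_D+1)D$. The normal bundle of $\pi^*\G$ is
$\OO(-\sum\ell_DD)$. Its degree on an exceptional curve $D$ is $D^2+z_D$, where
$z_D$ counts the singular points on $D$ with positive multiplicities
\cite[Chapter 2]{Br}. Hence
\[
\Lambda\cdot D=(\D-D)\cdot D-z_D\le0 .
\]
So $\Lambda-M$ is exceptional and has non-positive degree on every exceptional
curve. It is therefore effective: $\ell_D+1\ge m_D$.

At the point where a separatrix $\{y=0\}$ meets an exceptional curve
$D=\{x=0\}$, we have $\pi^*\omega=x^{\ell_D}(ay\,dx+bx\,dy)$ with $b(0)\ne0$ and
$a(0)/b(0)=m_D$. On the separatrix,
$\eta=(\ell_D+1-a/b)\,dx/x+db/b$, and the residue is $\ell_D+1-m_D$.
\end{proof}

\subsection{Positivity of the residues}

\begin{prop}\label{P:positive}
Suppose that $\F$ has no separatrix at the origin. Then, at the points of
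$\tilde V$ over $S\setminus S'$, the form $\eta$ has at worst simple poles, with
non-negative rational residues.
\end{prop}

\begin{proof}
Let $(a,b)\in Q$ lie over $S\setminus S'$, and cut by a plane transverse to $S$.
Let $\delta(a,b)$ be the difference of the levels of the two resulting curves,
and $\rho(a,b)$ the ratio of their weights. By equireduction, $\delta$ and
$\rho$ do not depend on the plane and are locally constant.

We claim that $\delta$ extends to a locally constant function on $Q$. Let
$(a,b)\in Q$ lie over any point $p$, and let $H$ be a general three-dimensional
section at $p$. The surface $a\cap H$ is irreducible. Indeed, the hypersurface
which Lemma \ref{L:lift} attaches to one of its components shares a piece of
leaf with $a$, and so contains $a$. The same holds for $b\cap H$. Let $h$ and
$w$ be the level and weight functions of a reduction of $\F|_H$.

Each local irreducible component of $Q$ at $(a,b)$ maps onto a branch of $S$. It
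therefore contains pairs $(a',b')$ over points $p'\ne p$ of $S\cap H$
arbitrarily close to $p$. The reduction of $\F|_H$ induces a reduction on a
general plane of $H$ through $p'$, and $h$ induces its level function up to an
additive constant. Hence $\delta(a',b')=h(a\cap H)-h(b\cap H)$. This value is
the same for all the local components, and the claim follows.

The set $\{\delta\neq0\}$ is open, closed and disjoint from the diagonal. By
Proposition \ref{P:Rossi} it is empty. By Lemma \ref{L:weights}, all the
separatrices have level zero, both on $H$ and on the planes. The additive
constant above is then zero, and so $w$ induces a weight function on the planes.
The same argument now shows that $\rho$ extends to a locally constant function
on $Q$, and that $\rho=1$. We conclude by Lemma \ref{L:plane}.
\end{proof}

\section{An inequality of Hartogs type}\label{S:Hartogs}

\subsection{Statement}
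Assume that the conclusion of Proposition \ref{P:positive} holds. We replace
$\eta$ by a positive integral multiple, so that its residues along $\tilde S$
are integers. In the \emph{polar case}, when they are not all zero, let $P$ be
the residue divisor of $\eta$ on $\tilde V$. In the \emph{holomorphic case},
when they are all zero, let $P=\tilde S$. In both cases $P$ is a non-zero
effective Weil divisor.

Let $H$ be a general three-dimensional section at the origin, and choose the
coordinates so that $H=\{t_2=0\}$. Put $L_c=\{t_2=c\}\subset B$. Let
$\tilde V_c\subset\tilde V$ be the preimage of $L_c$, and let $P_c$ be the
restriction of $P$ to $\tilde V_c$. The images of $S\cap S'$ and of the critical
points of $t|_S$ lie in a curve $\Sigma\subset B$ with $\Sigma\cap L_0=\{0\}$.
Thus $P_0=\sum\mu_iC_i$, where the $C_i$ are disjoint punctured discs along
which $\tilde V_0$ is smooth. For a holomorphic $1$-form $\theta$ on their
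union, set
\[
\res(\theta)=\sum_i\mu_i\cdot
(\text{residue of $\theta|_{C_i}$ at the puncture}).
\]

\begin{prop}\label{P:Hartogs}
In the holomorphic case, $\res(\eta)=0$. In the polar case, let
$g\in\OO_{H,0}$ be a function whose divisor on $\tilde V_0$ equals $mP_0$,
$m\ge1$, near the support of $P_0$. Then
\[
\re\,\res\Bigl(\frac{dg}{g}-m\eta\Bigr)\ge0 .
\]
\end{prop}

The function $g$ need not have an extension to $\C^4$ which vanishes on $mP$.
This is the reason for the determinants in the proof.

\subsection{Away from the origin}
On the nearby sections the analogous statement is elementary.

\begin{lemma}\label{L:away}
Let $c\neq0$ be small, and let $C$ be a branch of $P_c$ at a point $a$. In the
holomorphic case, $\eta|_C$ has zero residue at $a$. In the polar case, let $f$
be a holomorphic germ on $(\tilde V_c,a)$ and let $\alpha\ge0$ be rational.
Suppose that the order of $f$ along each branch of $P_c$ is at least the
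coefficient of that branch in $\alpha P_c$, with equality for $C$. Then the
residue of $(df/f-\alpha\eta)|_C$ at $a$ is a non-negative rational number.
\end{lemma}

\begin{proof}
Resolve the singularities of the irreducible component of $(\tilde V_c,a)$
containing $C$. The residue divisor of $df/f-\alpha\eta$ has degree zero on the
exceptional curves. Its non-exceptional part is rational and effective, and does
not contain $C$. By negative definiteness the whole divisor is rational and
effective, so it meets $C$ non-negatively. In the holomorphic case the residue
divisor of $\eta$ is exceptional and numerically trivial, hence zero.
\end{proof}

\subsection{Proof of Proposition \ref{P:Hartogs}}
In the holomorphic case, the trace of $\eta|_{\tilde S}$ is a closed holomorphic
$1$-form on $B\setminus\Sigma$. Its integral over a circle
$\gamma\subset L_0$ centered at the origin is $2\pi i\res(\eta)$. This integral
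does not change when $\gamma$ is translated to a nearby line $L_c$, and there it
vanishes by Lemma \ref{L:away}.

We turn to the polar case. Let $a$ be a point of $P$ over $t\notin\Sigma$, and
let $\mu_a$ be the multiplicity of $P$ at $a$. Near $a$ we can write
$\eta=\mu_a\,d\xi_a/\xi_a$, where $(t_1,t_2,\xi_a)$ are coordinates on
$\tilde V$ and $\xi_a$ is unique up to a constant factor. Let $e$ be the sum of
the $\mu_a$ over a fiber of $t$.

Let $\I_j$ be the ideal of functions on $\C^4\setminus\{0\}$, near the origin,
whose lift to $\tilde V$ vanishes on $jP$. It is coherent, and all the
associated components of $\OO/\I_j$ have dimension two. Such an ideal extends
coherently across a point \cite{ST}. Fix $t^0\in L_0\setminus\{0\}$. Near the
points of $S$ over $t^0$, the conductor of $\nu$ vanishes only on $S$. We may
therefore fix $j$ so large that arbitrary functions divisible by
$\xi_a^{j\mu_a}$, given at the points $a$ of $P$ over $t^0$, are induced by
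germs of sections of $\I_j$.

Let $f_1,\dots,f_{ek}$ be sections of $\I_j$ on a fixed Stein neighborhood of
$S$. Expand them in powers of the $\xi_a$, and let $\Delta(t)$ be the
determinant of the square matrix whose columns are indexed by these sections and
whose rows are the coefficients of
\[
\xi_a^{\,i},\qquad a\in P \text{ over } t,\quad j\mu_a\le i<(j+k)\mu_a .
\]
Locally on $B\setminus\Sigma$, this is a holomorphic function defined up to a
constant factor.

\medskip
\noindent\emph{Claim.} If $\Delta$ has no zero on a circle $\gamma\subset L_0$
centered at the origin, then $\frac1{2\pi i}\int_\gamma d\Delta/\Delta\ge0$.
\medskip

Translate $\gamma$ to a nearby line $L_c$. The zeros of $\Delta$ in
$L_c\setminus\Sigma$ contribute positively to the integral. It remains to
examine a point of $L_c\cap\Sigma$. Let $u$ be a coordinate of $L_c$ centered
there. For rational $\alpha$, consider the vectors $(c_i)\in\C\{u\}^{ek}$ such
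that $\sum c_if_i$ vanishes on $\alpha P_c$ over a neighborhood of the point.
They form a decreasing filtration by saturated submodules. Passing to a basis
adapted to this filtration multiplies $\Delta$ by a unit.

Group the rows according to the value $\alpha=i/\mu_a$. The matrix is now block
triangular. The diagonal block of index $\alpha$ has entries
$(f/\xi_a^{\alpha\mu_a})|_{\xi_a=0}$, with $f$ vanishing on $\alpha P_c$. Its
columns are independent by the choice of the basis, and as $\Delta\not\equiv0$
all these blocks are square. The logarithmic differential of a non-zero entry is
the restriction of $df/f-\alpha\eta$ to a branch of $P_c$. By Lemma
\ref{L:away}, the entry has the form
\[
\exp(\phi)\,u^{r}v,\qquad r\in\mathbb Q_{\ge0},
\]
where $v$ is a holomorphic unit, and $\phi$ a meromorphic function, in a root of
$u$. The function $\phi$ comes from the higher order poles of $\eta$, if any,
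and can be taken to depend only on the row. It follows that $\Delta$ has the
same form. So its zeros do not accumulate at the point, and the contribution of
the point is an exponent $r\ge0$. This proves the Claim.

\medskip
By the choice of $j$ and Cartan's Theorem B, there are sections
$b_1,\dots,b_{em}$ of $\I_j$ whose determinant $\Delta_0$, formed with $k=m$,
does not vanish at $t^0$. Choose $\gamma$ avoiding the zeros of $\Delta_0$.
Extend $g$ to a function independent of $t_2$, and apply the Claim with $k=mN$
to the sections
\[
b_i\,g^{l},\qquad 1\le i\le em,\quad 0\le l<N .
\]
On $L_0$ their matrix is block triangular with respect to $l$, and
\[
\Delta=\pm\,\Delta_0^N\prod_a
\Bigl(\bigl(g/\xi_a^{m\mu_a}\bigr)\big|_{\xi_a=0}\Bigr)^{m\mu_aN(N-1)/2}.
\]
Consequently
\[
\frac{N}{2\pi i}\int_\gamma\frac{d\Delta_0}{\Delta_0}
+\frac{mN(N-1)}{2}\,\res\Bigl(\frac{dg}{g}-m\eta\Bigr)\ge0 .
\]
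Divide by $N^2$ and let $N$ tend to infinity. \qed

\section{Functions with prescribed zeros on a leaf}\label{S:functions}

In this section $\G$ is a germ of foliation on $(\C^3,0)$ which is
non-dicritical outside the origin and has no separatrix at the origin. Let
$\pi\colon Y\to(\C^3,0)$ be as in Theorem \ref{T:reduction}. The fiber
$Y_0=\pi^{-1}(0)$ is a union of smooth projective surfaces, and it contains the
non-invariant components of $\E$. Fix a $\pi$-ample divisor $A$ such that $-A$
is effective with support $\E$.

\subsection{The surface of leaves}\label{S:leaves}
Through a point of $Y$ there is at most one convergent germ of invariant surface
not contained in $\E$. It is smooth and has normal crossings with $\E$. Using
these germs as charts we obtain a smooth surface $\LL$, with uncountably many
connected components, injectively immersed in $Y$. An irreducible curve of
$\LL\cap\E$ is called \emph{vertical} if it lies in $Y_0$, and \emph{horizontal}
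otherwise. We record four properties.

\smallskip
(a) The curves of $\LL$ lying in invariant components of $\E$ are finite in
number, and each is a whole irreducible component of $\sing(\pi^*\G)$. This
follows from Theorem \ref{T:reduction}(3). Thus the vertical ones among them are
compact, and the horizontal curves are closed in $Y$ and meet $Y_0$.

(b) An irreducible compact curve of $Y_0$ with a branch in a chart of $\LL$ is a
compact vertical curve of $\LL$. In an invariant component this is (a).
Otherwise the curve is tangent to the foliation and lies in a non-invariant
component. There $\tau\le2$, and the local product structure places each of its
branches in a chart of $\LL$.

(c) Let $\eta$ be Bott's form of $\G$, pulled back to $\LL$. Along a vertical
curve in a non-invariant component $D$, its residue is the order of
$\pi^*\omega$ along $D$. This order is positive, since $D$ is contracted to a
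point and is not invariant.

(d) Every finite set of compact vertical curves has a negative definite
intersection matrix, since the effective divisor $-A|_\LL$ contains these curves
and has negative degree on each of them.

\subsection{A Zariski decomposition}

\begin{lemma}\label{L:Zariski}
Let $P$ be a non-zero effective horizontal divisor on $\LL$. For each rational
$\eps>0$ there is an effective $\mathbb Q$-divisor $Z_\eps$, supported on
finitely many compact vertical curves, such that the numbers
$c_T(\eps)=(P+Z_\eps)\cdot T$, for $T$ vertical, satisfy:
\begin{enumerate}
\item $c_T(\eps)\ge0$, and only finitely many of them are non-zero;
\item $c_T(\eps)\le\eps A\cdot T$ whenever $T$ is compact;
\item $\eps^{-1}\sum_Tc_T(\eps)\to\infty$ as $\eps\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be a finite set of compact vertical curves. By (d) and Zariski
decomposition, there is a smallest effective $\mathbb Q$-divisor $Z$ supported
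on $\Gamma$ with $(P+Z)\cdot T\le\eps A\cdot T$ for all $T\in\Gamma$. Equality
holds for the components of $Z$, so $Z$ is determined by its support and
$(P+Z)\cdot T\ge0$ for every vertical $T$. By minimality, $Z$ does not decrease
when $\Gamma$ grows or when $\eps$ decreases.

Let $F$ be the divisor on $\LL$ defined by the maximal ideal of the origin. Its
components are the vertical curves, and $F\cdot T\le0$ for compact $T$. If $Z$
has $k$ components, then
\[
\eps k\le\sum_T(P+Z)\cdot T\le F\cdot(P+Z)\le F\cdot P .
\]
Hence $Z$ stabilizes as $\Gamma$ grows. Its stable value $Z_\eps$ satisfies (1)
and (2).

If the number of components of $Z_\eps$ tends to infinity as $\eps\to0$, the
first inequality above gives (3). Otherwise the support of $Z_\eps$ is a fixed
compact set $K$ for all small $\eps$. Some vertical curve $T\not\subset K$ must
meet $K$ or $P$. Indeed, if none did, $K$ would be non-empty, compact and open
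in $\LL\cap Y_0$. Then $\pi$ would map a neighborhood of $K$ in $\LL$ properly
onto an invariant surface through the origin, against our assumption. For this
curve $T$, the number $c_T(\eps)$ is positive and does not decrease as
$\eps\to0$. This gives (3).
\end{proof}

\subsection{Construction of functions}

\begin{prop}\label{P:functions}
Let $C$ be an effective $\mathbb Q$-divisor on $\LL$ whose support $|C|$
consists of horizontal curves and finitely many compact vertical curves. Let
$\eps>0$ be rational, and suppose that $C\cdot T\le\eps A\cdot T$ for every
compact vertical curve $T$. Given finitely many points of $|C|\cap Y_0$, there
are $m\ge1$ and $g\in\OO_{\C^3,0}$ such that, near these points, the divisor of
$g$ on $\LL$ is $m(C-2\eps A|_\LL)$.
\end{prop}

\begin{proof}
A neighborhood $W$ of $|C|$ in $\LL$ is a locally closed smooth surface of $Y$.
For sufficiently divisible $k$, the divisor $kC\subset W$ is a closed subspace
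of $Y$, and a local complete intersection. Let $\I$ be its ideal, let
$\beta\colon\hat Y\to Y$ be the blow-up of $\I$, and write
$\I\OO_{\hat Y}=\OO(-G)$. We claim that, for $k$ large and divisible,
\begin{equation}\label{E:nef}
G\cdot\hat\sigma\le\tfrac32\,\eps k\;\beta^*A\cdot\hat\sigma
\end{equation}
for every irreducible curve $\hat\sigma$ in the fiber of $\hat Y$ over the
origin. This is clear when $\beta$ contracts $\hat\sigma$. Otherwise put
$\sigma=\beta(\hat\sigma)$. There are three cases.

\smallskip
\emph{The curve $\sigma$ lies in $|C|$.} The bundle $(\I/\I^2)|_\sigma$ is an
extension of $\OO_W(-kC)|_\sigma$ by the conormal bundle of $W$ restricted to
$\sigma$. For large $k$ both line bundles have non-negative degree after
twisting by $\eps kA$, so the twisted extension is nef. As $\beta^{-1}(\sigma)$
is the associated projective bundle, with tautological class $-G$, we obtain
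\eqref{E:nef}. There are only finitely many such $\sigma$.

\smallskip
In the other cases $G\cdot\hat\sigma$ is the colength of the ideal generated by
$\I$ on the normalization of $\sigma$.

\smallskip
\emph{The curve $\sigma$ is another compact vertical curve of $\LL$.} The
colength is $kC\cdot\sigma$, which is at most $\eps kA\cdot\sigma$.

\smallskip
\emph{The curve $\sigma$ is not a curve of $\LL$.} By (b), none of its branches
lies in $W$. Let $D$ be a component of $Y_0$ containing $\sigma$. The curve
$W\cap D$ is smooth. Hence
\[
\I\OO_D=\OO_D(-\Gamma_D)\cdot\J_k ,
\]
where $\Gamma_D$ is the reduced union of the components of $|C|$ contained in
$D$, and $\J_k$ is cosupported at the isolated points of $|C|\cap D$. At such a
point $\J_k=(y,x^{k\mu})$, where $W\cap D=\{y=0\}$ and $\mu$ does not depend on
$k$.

The colength of $\J_k$ grows linearly with $k$, whereas $h^0(D,\eps kA)$ grows
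quadratically. So, for some $k_0$, there is a non-zero section $s$ of
$\J_{k_0}(\eps k_0A)$. If $k$ is a multiple of $k_0$, then $s^{k/k_0}$ is a
section of $\J_k(\eps kA)$. When $s|_\sigma\neq0$, the colength of $\J_k$ on
$\sigma$ is therefore at most $\eps kA\cdot\sigma$. For the finitely many curves
$\sigma$ of the present type on which $s$ vanishes, it is bounded independently
of $k$ by the sum of the orders of the functions $y$ on the branches of
$\sigma$. Finally, a multiple of $A|_D$ minus $\Gamma_D$ is ample. Altogether
$G\cdot\hat\sigma\le(\eps k+\kappa)A\cdot\sigma$, with $\kappa$ independent of
$k$ and $\sigma$. This proves \eqref{E:nef}.

\smallskip
Fix such a $k$. On the fiber over the origin, $\frac32\eps k\beta^*A-G$ is nef,
and $a\beta^*A-G$ is ample for large $a$. Hence $2\eps k\beta^*A-G$ is ample on
this fiber, and so relatively ample over a small ball. Some multiple
$\OO(l(2\eps k\beta^*A-G))\subset\OO_{\hat Y}$ is then generated by global
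sections, and these are functions on the ball. The surface $W$ lifts to
$\hat Y$, with $G|_W=kC$. A section which generates the sheaf at the lifts of
the given points is the required function, with $m=lk$.
\end{proof}

\section{Separatrices through dicritical points}\label{S:proofs}

\subsection{Existence of separatrices (Proof of Theorem \ref{THM:A})}
If $S=\emptyset$, then $\F$ has a holomorphic first integral by Malgrange's
theorem \cite{M}, and there is nothing more to prove. Assume $S\neq\emptyset$.

\medskip
\emph{Existence for $n=4$.} Suppose that $\F$ has no separatrix at the origin.
By Proposition \ref{P:positive} we are in the setting of Section
\ref{S:Hartogs}, whose notation we keep. By Lemma \ref{L:lift}, $\G=\F|_H$ has
no separatrix at the origin either, so Section \ref{S:functions} applies to it.

Near a point of a horizontal curve over $p\ne0$, the surface $\LL$ is the
normalization of a separatrix of $\G$ at $p$. Every separatrix at a point of
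$(S\cap H)\setminus\{0\}$ arises in this way. We may thus identify $\tilde V_0$,
near $\tilde S$, with an open subset of $\LL$. The closure of $P_0$ becomes a
non-zero effective horizontal divisor, which we now denote by $P$. The form
$\eta$ has no pole along horizontal curves lying over regular points of $\G$.
So, on $\LL$,
\[
\Res\eta=P+R\ \text{ in the polar case},\qquad
\Res\eta=R\ \text{ in the holomorphic case},
\]
where $R=\sum r_TT$ is vertical.

Let $Z_\eps$ be given by Lemma \ref{L:Zariski}. By (a) and (c) of
\S\ref{S:leaves}, we have $r_T\ge1$ except for finitely many compact curves $T$.
For these, $c_T(\eps)=O(\eps)$. Therefore
\begin{equation}\label{E:large}
\eps^{-1}\re\bigl(R\cdot(P+Z_\eps)\bigr)
=\eps^{-1}\sum_T\re(r_T)\,c_T(\eps)\longrightarrow+\infty
\qquad(\eps\to0).
\end{equation}

In the holomorphic case, $R\cdot Z_\eps=0$ because $Z_\eps$ is compact, and
$R\cdot P=\res(\eta)=0$ by Proposition \ref{P:Hartogs}. This contradicts
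\eqref{E:large}.

In the polar case, write $-A|_\LL=E'+E''$, where $E'$ is supported on $|P|$ and
$E''$ has no component in common with $P$. For small $\eps$ the divisor
$C=P-2\eps E'+Z_\eps$ is effective and its support contains $|P|$. It satisfies
$C\cdot T\le c_T(\eps)\le\eps A\cdot T$ for every compact vertical $T$.
Proposition \ref{P:functions} gives a function $g$ whose divisor near the finite
set $|P|\cap Y_0$ is
\[
m(P+Z_\eps+2\eps E'').
\]
After shrinking, $g$ satisfies the hypothesis of Proposition \ref{P:Hartogs}.
Since $(P+R)\cdot Z_\eps=0$, we find
\[
\frac1m\res\Bigl(\frac{dg}{g}-m\eta\Bigr)
=(Z_\eps+2\eps E''-R)\cdot P
=2\eps\,E''\cdot P-R\cdot(P+Z_\eps).
\]
By \eqref{E:large} the real part is negative for small $\eps$. This contradicts
Proposition \ref{P:Hartogs}. Hence $\F$ has a separatrix $V_0$ at the origin.

\medskip
\emph{The other separatrices for $n=4$.} The set of pairs $(a,b)\in Q$ with
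$a\not\subset V_0$ and $b\subset V_0$ is open, closed and disjoint from the
diagonal. Let $V_1$ be the hypersurface attached to it by Proposition
\ref{P:Rossi}, with $V_1=\emptyset$ if the set is empty. Consider an irreducible
component of $\tilde S$ whose separatrices do not lie in $V_0$. Its image is a
punctured surface, which meets $V_0$ at least along a punctured curve. So it has
points $a$, arbitrarily close to the origin, which occur in such pairs. These
separatrices lie in $V_1$. By connectedness, so do all the separatrices of the
component near the origin. Thus $V_0\cup V_1$ contains the separatrices at all
the points of $S\setminus\{0\}$ near the origin.

\medskip
\emph{Conclusion.} For any $n\ge4$, take general sections $H\subset X$ of
dimensions three and four. The foliation $\F|_X$ is non-dicritical outside the
origin. The hypersurface just constructed in $X$ cuts $H$ along an invariant
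surface through the origin, which contains the separatrices of $\F|_H$ at all
the points of $(S\cap H)\setminus\{0\}$. Lemma \ref{L:lift} gives both
assertions of the theorem. \qed

\subsection{Algebraic separatrices (Proof of Corollary \ref{COR:B})}
Away from the origin, the cone over $\F$ in $\C^{n+1}$ is locally the product of
$\F$ by a disc. As $n+1\ge4$, Theorem \ref{THM:A} applies to it. Let $f$ be an
equation of the resulting hypersurface. Take a separatrix of $\F$ through a
point of a codimension two component of $\sing(\F)$. The function $f$ vanishes
on an open piece of the cone over this separatrix, and hence so do its
homogeneous parts. The separatrix is therefore algebraic. Such separatrices
exist, because $\sing(\F)$ has a component of codimension two \cite[p.~95]{J}
and Proposition \ref{P:semilocal} applies at its general point. \qed

\subsection{What is not proved}
Theorem \ref{THM:A} says nothing about foliations which are dicritical in
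codimension two or three, so it does not give Brunella's conjecture in full.
Nor do we obtain a local counterpart of the characterization of logarithmic
foliations in \cite{P}. The natural question is the following.

\begin{problem}
Let $\F$ be a germ of foliation on $(\C^n,0)$, $n\ge4$, whose only dicritical
point is the origin. Is $\F$ defined by a closed meromorphic $1$-form?
\end{problem}

\end{document}
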